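\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbf B}
\newcommand{\bS}{\mathbf S}
\newcommand{\bP}{\mathbf P}
\newcommand{\N}{\mathcal N}
\newcommand{\lp}{\preccurlyeq}
\newcommand{\gp}{\succcurlyeq}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\gap}{gap}

\title{Bi-parameter multipliers singular along two lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $n$-linear multipliers in the plane whose symbols are singular along a line in each of the two parameters. When the two lines coincide there are no $L^p$ estimates, as Muscalu, Pipher, Tao and Thiele showed for the double bilinear Hilbert transform. We prove that for every $n$ above an absolute constant this is the only obstruction: for non-degenerate lines, the local $L^2$ estimates hold if and only if the lines are distinct. The main tool is a bi-parameter covering theorem for the large local Fourier coefficients of a bounded function. The bilinear case is not settled.
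\end{abstract}

\maketitle

\section{Introduction}

Let $f,g$ be Schwartz functions in the plane, let $a,b\in\R\setminus\{0,1\}$, and consider the double bilinear Hilbert transform
\[
B_{a,b}(f,g)(x,y)=\mathrm{p.v.}\int_{\R^2}f(x-t,y-s)\,g(x-at,y-bs)\,\frac{dt}{t}\frac{ds}{s}.
\]
Muscalu, Pipher, Tao and Thiele \cite{mptt} proved that $B_{-1,-1}$ obeys no $L^p$ bound. Their test function is $e^{ixy}$, with which C. Fefferman \cite{fef} had made rectangular Fourier sums diverge. The mechanism is the identity
\[
(x-at)(y-as)-a(x-t)(y-s)=(1-a)(xy-ats)
\]
together with the divergence of $\int e^{its}\,\frac{dt\,ds}{ts}$. There is no such identity when $a\ne b$.

The general setting proposed in \cite[Section 8]{mptt} is the following. Let $\Gamma_1,\Gamma_2$ be subspaces of $\R^n$, and let $m$ satisfy
\begin{equation}\label{symbol}
|\partial_\xi^{\sigma}\partial_\eta^{\sigma'}m(\xi,\eta)|\le \dist(\xi,\Gamma_1)^{-|\sigma|}\dist(\eta,\Gamma_2)^{-|\sigma'|}
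\end{equation}
for sufficiently many multi-indices. Define
\[
T_m(f_1,\dots,f_n)(x,y)=\int_{\R^{2n}}m(\xi,\eta)\prod_{j=1}^n\widehat{f_j}(\xi_j,\eta_j)e^{i(x\xi_j+y\eta_j)}\,d\xi\, d\eta .
\]
The main theorem of \cite{mptt} bounds $T_m$ when both subspaces are $\{0\}$. The case of two lines is set aside there on account of the counterexample, in which however $\Gamma_1=\Gamma_2$. We show that this coincidence is the whole obstruction, provided that $n$ is large. As in \cite{mtt}, a line $\R(\alpha_1,\dots,\alpha_n)$ is \emph{non-degenerate} if $\alpha_1,\dots,\alpha_n$ and $\alpha_0:=-\sum_{j\ge1}\alpha_j$ are all nonzero.

\begin{theorem}\label{main}
There is an absolute constant $n_0$ with the following property. Let $n\ge n_0$, let $\Gamma_1,\Gamma_2\subset\R^n$ be non-degenerate lines, and let $2<p_1,\dots,p_n<\infty$ and $1<r<2$ satisfy $\sum 1/p_j=1/r$. Then
\[
\|T_m(f_1,\dots,f_n)\|_r\lesssim\prod_{j=1}^n\|f_j\|_{p_j}
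\]
holds uniformly over the symbols \eqref{symbol} if and only if $\Gamma_1\neq\Gamma_2$.
\end{theorem}

The constant $n_0$ given by the proof is large. In particular, we fall short of proving that $B_{a,b}$ is bounded for $a\ne b$.

In one parameter, symbols singular along a line were treated by Lacey and Thiele \cite{lt} and by Muscalu, Tao and Thiele \cite{mtt}. The case of a line and a point, posed as a question in \cite{mptt}, was solved for tensor products by Silva \cite{silva}, and in a wider range by Benea and Muscalu \cite{bm}. Dai and Lu \cite{dl} treated general symbols with some extra decay. In those works only one of the two parameters is modulation invariant. The two-dimensional bilinear Hilbert transforms of \cite{dt} and the triangular Hilbert transform, recently bounded in \cite{oai}, have a single dilation parameter. We know of no earlier estimate for the full class \eqref{symbol} with two non-degenerate lines.

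What has been missing is a way to organize wave packets that are modulated and dilated independently in the two variables. Call $B=(I\times J,\xi,\eta)$ a \emph{box}, and say that it is \emph{$\delta$-large} for $f$ if
\[
\Big|\avg_{I\times J}f(x,y)e^{-i(\xi x+\eta y)}\Big|\ge\delta .
\]
The function $e^{ixy}$ has large boxes of every eccentricity, with frequencies $(\xi,\eta)\approx(y,x)$. They cannot be arranged in few trees of constant frequency, so we let the frequency move. A \emph{forest} assigns to each $y\in\R$, measurably, a finite set of pairs $(I_T,\xi_T)$, called \emph{trees}. Its \emph{counting function} is $N(x,y)=\sum_T1_{I_T}(x)$. It \emph{$D$-covers} $(I,\xi)$ at $y$ if some tree at $y$ has $I\subset I_T$ and $|\xi-\xi_T|\le D/|I|$.

\begin{theorem}\label{cover}
There is an absolute constant $C$ with the following property. Let $|f|\le1$ and $0<\delta\le1/2$. Let $\B$ be a finite family of $\delta$-large boxes, and let $U$ be the union of their rectangles. Then there is a forest that $\delta^{-C}$-covers $(I,\xi)$ at \emph{every} $y\in J$, for each $(I\times J,\xi,\eta)\in\B$, and
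\[
\|N\|_q\lesssim_q\delta^{-C}|U|^{1/q},\qquad 1\le q<\infty .
\]
\end{theorem}

The one-parameter theory gives such a cover for a proportion $\delta/2$ of the points $y\in J$. The content of the theorem is that no point is missed, while the bound does not depend on the number of scales. Once every $y$ has a frequency $\xi(y)$ and every $x$ a frequency $\eta(x)$, the distinctness of the lines can be used on one rectangle at a time.

Section \ref{s:model} discretizes the operator, and Section \ref{s:one} collects one-parameter facts. Theorem \ref{cover} is proved in Section \ref{s:cover}. Sections \ref{s:main}, \ref{s:I} and \ref{s:II} prove the estimate in Theorem \ref{main}. Section \ref{s:counter} treats equal lines, and the last section has some remarks.

Throughout, $C$ denotes an absolute constant, which may change from line to line. It is important that exponents called $C$ never depend on $n$, on the lines, or on the $p_j$. Constants implied by $\lesssim$ may. We write $M_x,M_y$ for the maximal operators in one variable and $M=M_xM_y$.

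\section{Reduction to a model sum}\label{s:model}

Write $\Gamma_1=\R\alpha$ and $\Gamma_2=\R\beta$, with $\sum_{j=0}^n\alpha_j=\sum_{j=0}^n\beta_j=0$ and $|\alpha_j|,|\beta_j|\ge1$. Put $p_0=r'$.

A \emph{tile} $P$ consists of a \emph{row} $P'=(I,\xi)$ and a \emph{column} $P''=(J,\eta)$. Here $I,J$ are dyadic intervals with centers $x_I,y_J$, and $\xi\in|I|^{-1}\Z$, $\eta\in|J|^{-1}\Z$. We write $R_P=I\times J$. Let $\omega_j',\omega_j''$, $0\le j\le n$, be fixed unit intervals such that
\begin{equation}\label{sep}
\text{every }t\in\R\text{ is at distance}\ge2\text{ from at least two of the }\omega_j',
\end{equation}
and likewise for the $\omega_j''$. Let $\varphi_j,\psi_j$ be Schwartz functions with spectra in $\alpha_j\omega_j'$ and $\beta_j\omega_j''$. Set
\[
\varphi_{P',j}(x)=\frac{e^{i\alpha_j\xi x}}{|I|}\varphi_j\Big(\frac{x-x_I}{|I|}\Big),\qquad
\psi_{P'',j}(y)=\frac{e^{i\beta_j\eta y}}{|J|}\psi_j\Big(\frac{y-y_J}{|J|}\Big),
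\]
and $F_j(P)=|\langle f_j,\varphi_{P',j}\otimes\psi_{P'',j}\rangle|$. We will prove that
\begin{equation}\label{model}
\sum_{P\in\bP}|R_P|\prod_{j=0}^nF_j(P)\lesssim\prod_{j=0}^n|E_j|^{1/p_j}\qquad\text{if }|f_j|\le1_{E_j},
\end{equation}
for every finite set $\bP$ of tiles and all $2<p_j<\infty$ with $\sum_{j=0}^n1/p_j=1$. The constant involves only finitely many Schwartz seminorms of each $\varphi_j,\psi_j$. Since the set of exponents is open, multilinear interpolation \cite{mtt} upgrades \eqref{model} to the strong type estimate.

This implies the estimate in Theorem \ref{main}, by the usual Whitney decomposition \cite{mtt} in each parameter. In the variables $\theta_j=\xi_j/\alpha_j$, where $\xi_0=-\sum_{j\geq1}\xi_j$, the line $\Gamma_1$ is the diagonal $\R\mathbf 1$ of the hyperplane $\sum\alpha_j\theta_j=0$. Choose a smooth compactly supported $\chi$ on this hyperplane, vanishing on a large neighborhood of the diagonal, with $\sum_{k,l\in\Z}\chi(2^k\theta-l\mathbf 1)=1$ off the diagonal. Split $\chi$ into finitely many pieces, each supported in the middle half of a cube $\omega_0'\times\dots\times\omega_n'$. If $n$ of these intervals came within distance $2$ of some $t$, the relation $\sum\alpha_j(\theta_j-t)=0$ would place the piece near $t\mathbf 1$. Hence \eqref{sep} holds.

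Do the same in $\eta$. Extend the product of $m$ with two rescaled pieces smoothly to the product of the two cubes, and expand it in a Fourier series. The coefficients decay rapidly, uniformly in the scales, and the exponentials translate $\varphi_j$ and $\psi_j$. Finally, cut the integral $\int T_m(f_1,\dots,f_n)f_0$ into dyadic rectangles and average over the position within a rectangle. The form is then dominated by a convergent superposition of sums as in \eqref{model}.

\section{The one-parameter case and other preliminaries}\label{s:one}

Fix three shifted dyadic grids such that every interval $I$ lies in an interval $I^\sharp$ of one of them with $|I^\sharp|\le8|I|$. By $AI$ and $AR$ we denote concentric dilates. The following is the familiar selection argument of time-frequency analysis \cite{lt}, in a simple form.

\begin{lemma}\label{oned}
Let $|g|\le1$ on $\R$. Consider finitely many pairs $(I,\xi)$, with $I$ in one grid and $|\avg_Ige^{-i\xi x}|\ge\delta$. There is a subfamily $\{(I_T,\xi_T)\}$ which $8\delta^{-2}$-covers all the pairs, and whose counting function $N$ satisfies $\int N\le2\delta^{-2}|\bigcup I|$ and $\int N^2\le8\delta^{-4}|\bigcup I|$.
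\end{lemma}

\begin{proof}
Let $D=8\delta^{-2}$. Run through the pairs in order of decreasing length, and select each one that is not $D$-covered by those already selected. Let $\lambda$ be the maximum of $|I_0|^{-1}\sum_{I_T\subset I_0}|I_T|$ over grid intervals $I_0$, and fix a maximizing $I_0$. Let $h=\sum_{I_T\subset I_0}c_Te^{i\xi_Tx}1_{I_T}$, with $|c_T|=1$ chosen so that $\langle g,h\rangle\ge\delta\lambda|I_0|$. Two distinct summands have inner product at most $2|I_T\cap I_{T'}|/D$, and $\sum|I_T\cap I_{T'}|\le2\lambda^2|I_0|$. So $\delta^2\lambda^2\le\|h\|_2^2/|I_0|\le\lambda+4\lambda^2/D$, whence $\lambda\le2\delta^{-2}$. Both bounds follow.
\end{proof}

Write $\langle g\rangle_{J,d}=|J|^{-1}\int|g(y)|(1+|y-y_J|/|J|)^{-d}dy$.

\begin{lemma}\label{tree}
Let $d\ge2$, and let $\mathcal J$ be a finite set of dyadic intervals. Suppose that each $\phi_J$ has mean zero and $|\phi_J|+|J||\phi_J'|\le|J|^{-1}(1+|y-y_J|/|J|)^{-d-2}$. Then
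\[
\sum_{J\in\mathcal J}|J||\langle g,\phi_J\rangle|^2\lesssim\int\sup_{J\in\mathcal J,\,y\in J}\langle g\rangle_{J,d}^2\,dy .
\]
\end{lemma}

Indeed, the standard size estimate bounds the left side by a multiple of $|\bigcup J|\sup_J\langle g\rangle_{J,d}^2$; see \cite[Lemmas 3.2, 3.3]{mptt} and \cite[Chapter 2]{ms}. One applies it to the intervals on which $\langle g\rangle_{J,d}$ has a given dyadic size.

\begin{lemma}\label{enlarge}
Let $|f|\le1$, $A\ge1$, $\delta\le 1/2$ and $R=I\times J$. Suppose that $|\Phi|\le A$, that $\Phi$ has variation at most $A$ on each horizontal and vertical segment of $R$, and that $|\avg_Rf\overline\Phi e^{-i(\xi x+\eta y)}|\ge\delta$. Then for some integers $|k|,|l|\le(A/\delta)^C$ the box $(R,\xi+2\pi k/|I|,\eta+2\pi l/|J|)$ is $(\delta/A)^C$-large.
\end{lemma}

\begin{proof}
A Fej\'er mean of $\Phi$ of order $(A/\delta)^C$ approximates it within $\delta/2$ in the mean on $R$, and its coefficients are at most $A$.
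\end{proof}

The last lemma is a Solyanik estimate; compare \cite{hp}.

\begin{lemma}\label{sol}
If a set $E$ has density at most $\varepsilon$ in each of finitely many rectangles with union $U$, then $|E\cap U|\le4\sqrt\varepsilon\,|U|$.
\end{lemma}

\begin{proof}
A finite union of intervals has a subcover with overlap at most two. Let $U_1$ be the union of those horizontal segments of the rectangles in which $E$ has density at most $\sqrt\varepsilon$. Then $|E\cap U_1|\le2\sqrt\varepsilon|U|$. The set $U\setminus U_1$ has density at most $\sqrt\varepsilon$ in each vertical segment of a rectangle, so $|U\setminus U_1|\le2\sqrt\varepsilon|U|$.
\end{proof}

\section{Proof of Theorem \ref{cover}}\label{s:cover}

By Lemma \ref{enlarge} we may replace $I\times J$ by $I^\sharp\times J^\sharp$, and so assume that all rectangles belong to one product grid. Using $(AI)^\sharp\times(AJ)^\sharp$ instead gives the following form of the theorem, which is the one used later.

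\begin{corollary}\label{coverA}
In Theorem \ref{cover}, let also $A\ge1$. There is a forest, with finitely many different trees in all, that $(A/\delta)^C$-covers $(AI,\xi)$ at every $y\in AJ$, for each box. It satisfies $\|N\|_q\lesssim_q(A/\delta)^C|U|^{1/q}$.
\end{corollary}

Write $B=(R_B,\xi_B,\eta_B)$ and $R_B=I_B\times J_B$. Let $L$ be a power of $2$ comparable to a large power of $1/\delta$. It will be chosen last, and the exponents $C$ in Steps 1--5 below do not depend on it. Put $D=L^2$.

Order the boxes once and for all so that $|I_B|$ is non-increasing. For each $y$, run through the boxes with $y\in J_B$, and select $(I_B,\xi_B)$ as a tree unless it is $D$-covered by a tree already selected. Let $E_B\subset J_B$ be the set of $y$ at which $B$ is selected. This forest has the covering property, $N=\sum1_{I_B\times E_B}$, and
\begin{equation}\label{separated}
|\xi_B-\xi_{B'}|>D/|I_B|\quad\text{if }B\ne B',\ I_B\subset I_{B'},\ E_B\cap E_{B'}\ne\emptyset .
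\end{equation}

\begin{proposition}\label{leaves}
Let $0<\kappa<1/3$ and $0<\varepsilon\le1$. Let $G\subset\R^2$ have density at most $\varepsilon$ in $R_B$ for all $B$ in a subfamily $\B'$. Put $E_B'=\{y\in E_B:I_B\times\{y\}\subset G\}$. Then
\[
\sum_{B\in\B'}|I_B||E_B'|\lesssim_\kappa\delta^{-C}\varepsilon^{1-\kappa}\Big|\bigcup_{B\in\B'}R_B\Big| .
\]
\end{proposition}

This implies the theorem. For a set $X$ of finite measure let $G_s=\{M_x1_X>2^{-s-1}\}$, so that $|G_s|\lesssim2^s|X|$. Then
\[
\int_XN\le\sum_{s\ge0}2^{-s}\sum_B|I_B|\,|\{y\in E_B:I_B\times\{y\}\subset G_s\}| .
\]
By the strong maximal theorem, the rectangles in which $G_s$ has density about $\varepsilon$ cover a set of measure $\lesssim|U|^{3\kappa}(\varepsilon^{-1-\kappa}|G_s|)^{1-3\kappa}$. Apply the proposition and sum over dyadic $\varepsilon$ and over $s$. We get $\int_XN\lesssim\delta^{-C}|U|^{3\kappa}|X|^{1-3\kappa}$. As $N$ is supported in $U$ and $\kappa$ is arbitrary, the $L^q$ bounds follow.

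\begin{proof}[Proof of Proposition \ref{leaves}]
Put $v_B=\varepsilon^{\kappa-1}|E_B'|/|J_B|\le1$, and call $\sum v_B|R_B|$ the \emph{mass} of a family. Let $G_x$ be the vertical slice of $G$. Suppose $X_B\subset I_B$ consists of points with $|G_x\cap J_B|\le A\varepsilon|J_B|$. Using maximal intervals $J_B$ for each $x$, we see that for any family
\begin{equation}\label{slices}
\Big|\bigcup X_B\times E_B'\Big|\le A\varepsilon\Big|\bigcup R_B\Big| .
\end{equation}
For $A=2$ we can take $|X_B|\ge|I_B|/2$. The sets $I_B\times E_B$ with $|\xi_B-\theta|\le D/(2|I_B|)$ are disjoint by \eqref{separated}. So for every $\theta\in\R$ and every rectangle $R$,
\begin{equation}\label{horizontal}
\sum\big\{v_B|R_B|:\ R_B\subset R,\ |\xi_B-\theta|\le D/(2|I_B|)\big\}\le4|R| .
\end{equation}

Let $\lambda$ be the maximum, over subfamilies of $\B'$, of the mass divided by the area of the union. We assume that $\lambda$ exceeds a large multiple of $L^4$, depending on $\kappa$, and derive a contradiction. Keep only a maximizing subfamily. Call its union $\Omega$, and measure areas in units of $|\Omega|$. Put $V=\sum v_B1_{R_B}$. For $g\ge0$ we have $\int Vg=\sum v_B|R_B|\avg_{R_B}g\le\lambda\int_\Omega Mg$, by summing over the level sets of the averages. This gives the John--Nirenberg bound $\|V\|_q\lesssim_q\lambda$, as in \cite{cf}.

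\smallskip
\emph{Step 1: many boxes correlate with boxes that cross them.}
Let $e_B=c_Be^{i(\xi_Bx+\eta_By)}1_{R_B}$, with $|c_B|=1$ and $\langle f,e_B\rangle\ge\delta|R_B|$. Then
\begin{equation}\label{gram}
\delta^2\lambda^2\le\Big\|\sum v_Be_B\Big\|_2^2=\sum_{B,Q}v_Bv_Q\langle e_B,e_Q\rangle .
\end{equation}
Let $W$ be a power of $2$ comparable to a large multiple of $\delta^{-7}$. Translate the dyadic grid on the frequency axis by a uniform random amount from a long dyadic interval. Let $\omega_B\ni\xi_B$ and $H_B\ni\eta_B$ be its intervals of lengths $W/|I_B|$ and $W/|J_B|$. Define a strict partial order by
\[
B\prec Q\iff I_B\subsetneq I_Q,\quad J_Q\subsetneq J_B,\quad \omega_Q\subset\omega_B,\quad H_B\subset H_Q .
\]

Among the pairs with $R_B\subset R_Q$, those with $|\xi_B-\xi_Q|\le W/|I_B|$ contribute $O(\lambda)$ to \eqref{gram}, by \eqref{horizontal}. The others contribute $O(\|V\|_2^2/W)$. Next suppose that $I_B\subsetneq I_Q$ and $J_Q\subsetneq J_B$, and put $d_1=|\xi_B-\xi_Q||I_B|$, $d_2=|\eta_B-\eta_Q||J_Q|$. Then
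\[
|\langle e_B,e_Q\rangle|\lesssim\frac{|R_B\cap R_Q|}{(1+d_1)(1+d_2)},
\]
while $B\not\prec Q$ has probability at most $(d_1+d_2)/W$. So these incomparable pairs contribute $O(\lambda^2/W)$ on average. Call $Q$ \emph{central} if $\xi_Q$ is more than $32\delta^{-2}/|I_Q|$ away from the ends of $\omega_Q$. The expected mass of the non-central boxes is $O(\delta^{-2}\lambda/W)$. Fix a grid for which both bounds hold. Then
\begin{equation}\label{linked}
\sum_Qv_Q\Big|\sum_{B\prec Q}v_B\langle e_B,e_Q\rangle\Big|\ge\delta^2\lambda^2/4 .
\end{equation}

For $\zeta=(\theta,y)\in\R\times J_Q$ define
\[
\nu_Q=\sum_{B\prec Q}v_B|I_B|,\qquad u_Q(\zeta)=\frac1{\nu_Q}\sum_{B\prec Q}v_B\int e_B(x,y)e^{-i\theta x}dx ,
\]
with $u_Q=0$ if $\nu_Q=0$. Thus $|u_Q|\le1$. Since $I_B\subset I_Q$ and $\eta_B\in H_Q$ in this sum, for any $x\in I_Q$ we have
\begin{equation}\label{lip}
u_Q(\theta',y')=e^{i\eta_Q(y'-y)-ix(\theta'-\theta)}u_Q(\theta,y)+O\Big(\frac{W|y'-y|}{|J_Q|}+|\theta'-\theta||I_Q|\Big).
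\end{equation}
The inner sum in \eqref{linked} is at most $\nu_Q|J_Q|\sup_y|u_Q(\xi_Q,y)|$, and $\nu_Q|J_Q|\le\int_{R_Q}V$. The boxes with $\avg_{R_Q}(M_xV)^2>A^2\lambda^2$ therefore contribute $\lesssim(A\lambda)^{-1}\int V(M_xV)^2\lesssim\lambda^2/A$. Take for $A$ a large multiple of $\delta^{-2}$. It follows that a family of mass $\gtrsim\delta^4\lambda$ consists of central boxes $Q$ with
\begin{equation}\label{rich}
\avg_{R_Q}(M_xV)^2\le\delta^{-C}\lambda^2,\qquad\nu_Q\ge\delta^C\lambda|I_Q|,\qquad\sup_{y\in J_Q}|u_Q(\xi_Q,y)|\ge\delta^C .
\end{equation}
We call these boxes \emph{rich}.

\smallskip
\emph{Step 2: a random sample.}
Put each $B$ into a set $\bS$ independently with probability $Lv_B/\lambda$, and let $s=\sum_{B\in\bS}1_{R_B}$. Then $\mathbb E\|s\|_q^q\lesssim_qL^q$. The expected total area of the rich boxes in $\bS$ is $\gtrsim\delta^4L$.

Delete $B\in\bS$ if its rectangle meets that of another $B'\in\bS$ with
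\[
|I_B|\le L|I_{B'}|,\qquad |J_B|\le L|J_{B'}|,\qquad |\xi_B-\xi_{B'}|\le W/\min(|I_B|,|I_{B'}|).
\]
By \eqref{horizontal}, the expected deleted area is $\lesssim(L/\lambda)^2L^2\lambda\le1$. Let $\bS'$ be what remains. If two members of $\bS'$ have intersecting rectangles and intersecting intervals $\omega$, then one is more than $L$ times wider and the other more than $L$ times taller.

Fix $\zeta=(\theta,y)$ and a grid interval $I_0$. Consider the boxes $Q\in\bS'$ with $\theta\in\omega_Q$, $y\in J_Q$ and $I_Q\subset I_0$. This set is closed under passing to predecessors in $\bS'$. If two of its members have a common predecessor $B$, their rectangles meet and both their intervals $H$ contain $H_B$. By the previous paragraph they are then comparable. So the sets $\{B:B\prec Q\}$ are nested or disjoint, and $u_Q(\zeta)$ is a martingale with respect to them, for the weights $v_B|I_B|$.

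Let $\mathcal G(Q)$ be the set of grandchildren of $Q$ in $(\bS',\prec)$. Put
\[
\mathcal E_Q(\zeta)=\sum_{P\in\mathcal G(Q)}\nu_P|u_P(\zeta)-u_Q(\zeta)|^2+\Big(\nu_Q-\sum_{P\in\mathcal G(Q)}\nu_P\Big),
\]
\[
\gap(Q,P)=\#\{B\in\bS:I_P\subset I_B\subsetneq I_Q,\ J_B\supset J_Q\},\qquad
\mathcal H_Q=\sum_{P\in\mathcal G(Q)}\nu_P\gap(Q,P).
\]
Summing over the boxes $Q$ just considered, we obtain
\begin{equation}\label{mart}
\sum_Q\mathcal E_Q(\zeta)\lesssim\int_{I_0}V(x,y)\,dx,\qquad\sum_Q\mathcal H_Q\le2\int_{I_0}(Vs)(x,y)\,dx .
\end{equation}
The first bound is the orthogonality of martingale differences, applied to the even and to the odd generations. For the second, fix a box $B$ counted in $\nu_P$. The boxes above it form a chain, and the gaps along this chain count each member of $\bS$ containing $I_B\times\{y\}$ at most twice.

\smallskip
\emph{Step 3: typical sampled boxes.}
The set $Y_Q=\{y\in J_Q:|\avg_{I_Q}f(x,y)e^{-i\xi_Qx}|\ge\delta/2\}$ has density at least $\delta/2$ in $J_Q$. For each $y$, apply Lemma \ref{oned} to the boxes with $y\in Y_Q$. This gives a forest whose counting function has $L^2$ norm $\lesssim\delta^{-2}$. For central $Q$ and $y\in Y_Q$, it has a tree $(I_0,\theta_Q(y))$ with $I_0\supset I_Q$ and $\theta_Q(y)\in\omega_Q$. Sum \eqref{mart} over its trees and integrate in $y$. For central $Q\in\bS'$ we find
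\[
\mathbb E\sum_Q\int_{Y_Q}\mathcal E_Q(\theta_Q(y),y)\,dy\lesssim\delta^{-2}\lambda,\qquad
\mathbb E\sum_Q|Y_Q|\mathcal H_Q\lesssim\delta^{-2}\lambda L .
\]
Call $Q\in\bS'$ \emph{typical} if it is rich and
\begin{equation}\label{typical}
\avg_{y\in Y_Q}\mathcal E_Q(\theta_Q(y),y)\le\delta^{-C}L^{-1}\nu_Q,\qquad\mathcal H_Q\le\delta^{-C}\nu_Q .
\end{equation}
By Markov's inequality, for suitable $C$ the typical boxes have expected total area $\gtrsim\delta^4L$.

\smallskip
\emph{Step 4: typical boxes are pure.}
For any box $Q$ and $x\in I_Q$, list the boxes $B\in\bS$ with $x\in I_B\subsetneq I_Q$ and $J_B\supsetneq J_Q$, in our fixed order, as $B_1,B_2,\dots$. When the list is long enough, put
\[
\Phi_Q^{k,k'}(x,y)=u_{B_k}(\xi_{B_{k'}},y)\,e^{i\xi_{B_{k'}}x}.
\]
Let $c=\delta^C$ and $\tau=\delta^{-C}L^{-1/2}$. We call $Q$ \emph{pure} if there are $k,k'\le1/c$ and a set $X_Q\subset I_Q$ of density at least $c$ with the following property. For \emph{every} $y\in J_Q$ there are $\theta\in\R$ and $u\in\mathbb C$ such that
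\begin{equation}\label{pure}
|\theta-\xi_Q|\le\frac{D}{4|I_Q|},\qquad|u|\ge c,\qquad|\Phi_Q^{k,k'}(x,y)-ue^{i\theta x}|\le\tau\quad(x\in X_Q).
\end{equation}
We claim that, for suitable exponents, every typical $Q$ is pure.

On half of $Y_Q$, the quantity $\mathcal E_Q(\theta_Q(y),y)$ is at most twice its bound in \eqref{typical}. Cut both $J_Q$ and $\omega_Q$ into $10W$ equal parts. By pigeonholing we find two such points $\zeta_l=(\theta_l,y_l)$, $l=1,2$, with
\[
|\theta_1-\theta_2|\le\frac1{10|I_Q|},\qquad\delta^C|J_Q|\le|y_1-y_2|\le\frac{|J_Q|}{10W}.
\]
For $P\in\mathcal G(Q)$, formula \eqref{lip} shows that $|u_P|$ varies by $O(W/L)$ on $\omega_Q\times J_Q$. By \eqref{rich} and \eqref{typical}, the $\nu_P$-weighted mean of $|u_P|$ is at least $\delta^C$ at one point of this set, hence also at $\zeta_1$. As $\mathcal E_Q(\zeta_1)$ is small, $|u_Q(\zeta_1)|\ge\delta^C$.

For every $y\in J_Q$ we have $\sum_{\mathcal G(Q)}\nu_P^2/|I_P|\le\int_{I_Q}VM_xV\,dx$. By Markov's inequality, \eqref{rich} and \eqref{typical}, at least half of $\nu_Q$ is carried by \emph{good} grandchildren, those with
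\[
|u_P(\zeta_l)-u_Q(\zeta_l)|\le\delta^{-C}L^{-1/2}\ \ (l=1,2),\qquad\gap(Q,P)\le\delta^{-C},\qquad\nu_P\le\delta^{-C}\lambda|I_P| .
\]
Thus $\sum_{P\text{ good}}|I_P|\ge\delta^C|I_Q|$. For $x\in I_P$, both $P$ and its parent $\widetilde P$ are among the first $\gap(Q,P)$ entries of the list at $x$. Pigeonholing their positions gives $k,k'$ and a set $X_Q$ of density $\delta^C$, on which $B_k$ is a good $P$ and $B_{k'}=\widetilde P$.

For good $P$ consider the real number
\[
t_P=(\eta_P-\eta_Q)(y_2-y_1)-(x_{I_P}-x_{I_Q})(\theta_2-\theta_1),\qquad|t_P|\le1/5 .
\]
Compare $u_P(\zeta_1)$ and $u_P(\zeta_2)$ by \eqref{lip}. It follows that $e^{it_P}$, and hence $t_P$, is independent of $P$ up to $\delta^{-C}L^{-1/2}$.

Now let $y\in J_Q$ be arbitrary. Write $y=y_1+\varsigma(y_2-y_1)$, so that $|\varsigma|\le\delta^{-C}$, and put $\theta=\theta_1+\varsigma(\theta_2-\theta_1)$. By \eqref{lip}, up to an error $\delta^{-C}/L$, the number $u_P(\theta,y)$ equals $u_P(\zeta_1)e^{i\varsigma t_P}$ times a unimodular factor independent of $P$. So it is within $\delta^{-C}L^{-1/2}$ of a number $u$ independent of $P$, with $|u|\ge\delta^C$. Finally $|\theta-\xi_{\widetilde P}||I_P|\le\delta^{-C}/L$, and one more use of \eqref{lip} gives \eqref{pure}. This proves the claim.

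\smallskip
\emph{Step 5: the contradiction.}
Whether $Q$ is pure does not depend on whether $Q\in\bS$. Dividing by the sampling probabilities, we see that the expected mass of \emph{all} pure boxes is $\gtrsim\delta^4\lambda$. This mass never exceeds $\lambda$. So we can fix $\bS$ such that it is $\gtrsim\delta^4\lambda$ and $\|s\|_{2/\kappa}\lesssim_\kappa\delta^{-C}L$. Keep only the pure boxes with one pair $(k,k')$; they still have mass $\delta^C\lambda$. Remove from $X_Q$ the points with $|G_x\cap J_Q|>2\varepsilon|J_Q|/c$, which leaves density at least $c/2$.

Say that $Q$ is \emph{present} at the points of $I_Q\times E_Q'$ and \emph{active} at the points of $X_Q\times E_Q'$. Let $N_{\rm pr}$ and $N_{\rm ac}$ count these boxes. For some $\sigma=\delta^C$,
\[
\int N_{\rm pr}\le\varepsilon^{1-\kappa}\lambda,\qquad\int N_{\rm ac}\ge\sigma\varepsilon^{1-\kappa}\lambda .
\]
By \eqref{slices}, $N_{\rm ac}$ is supported in a set $G'\subset\Omega$ with $|G'|\le2\varepsilon/c$.

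At a point $z=(x,y)$, divide the present boxes $Q$ into \emph{classes} according to the set $\{B\in\bS:z\in R_B,\ I_B\subsetneq I_Q\}$. Arrange each class by $|J_Q|$, breaking ties in a fixed way. Divide it into \emph{cells} according to the set $\{B\in\bS:z\in R_B,\ J_B\supsetneq J_Q\}$. The cells are intervals of the arrangement, and there are at most $(s(z)+1)^2$ in all. Boxes in one cell have the same list at $x$, hence the same value $\Phi_Q^{k,k'}(z)$.

Let $n_1=\lceil4/\sigma\rceil$. Among the members of the class of $Q$ that precede $Q$ in the selection order, take the $n_1$ nearest to $Q$ on each side in the arrangement. Call them the \emph{partners} of $Q$ at $y$. They do not depend on $x\in I_Q$. Indeed, an earlier present box $\widetilde Q$ has $I_{\widetilde Q}\supset I_Q$, and it lies in the class of $Q$ exactly when no $B\in\bS$ has $y\in J_B$ and $I_Q\subset I_B\subsetneq I_{\widetilde Q}$.

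Cut each cell into blocks of $n_1$ consecutive boxes, the last one possibly shorter. In a block, every active box but the earliest has an active partner. So at least
\[
N_{\rm ac}-N_{\rm pr}/n_1-(s+1)^21_{G'}
\]
active boxes have an active partner in their own cell. By H\"older's inequality, $\int_{G'}(s+1)^2\lesssim_\kappa\delta^{-C}L^2\varepsilon^{1-\kappa}$. The integral of the last display is therefore at least $\sigma\varepsilon^{1-\kappa}\lambda/2\ge\frac\sigma2\int N_{\rm pr}$.

Consequently there are $Q$, $y$ and a partner $\widetilde Q$ such that, for $x$ in a subset of $I_Q$ of density at least $\sigma/(4n_1)$, both boxes are active and in one cell. On this set \eqref{pure} gives $|ue^{i\theta x}-\tilde ue^{i\tilde\theta x}|\le2\tau$. But $|\theta-\tilde\theta|\ge D/(2|I_Q|)$ by \eqref{separated}, so the set has density $O(\tau/c)$. This is a contradiction when $L$ is a sufficiently large power of $1/\delta$.
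\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:main}

Assume $\Gamma_1\ne\Gamma_2$. We prove \eqref{model}. A \emph{bump} for $(P,j)$ is a function
\[
\frac{e^{i(\alpha_j\xi x+\beta_j\eta y)}}{|R_P|}\Phi\Big(\frac{x-x_I}{|I|},\frac{y-y_J}{|J|}\Big),\qquad|\Phi(u,v)|+|\nabla\Phi(u,v)|\le\frac{1/100}{(1+|u|)^{2}(1+|v|)^{2}}.
\]
Let $\rho_j(P)$ be the supremum of $|\langle f_j,\phi\rangle|$ over these bumps. Let $\varepsilon_j(P)$ be the average of $1_{E_j}$ adapted to $R_P$ with the weight $(1+|u|)^{-2}(1+|v|)^{-2}$. Then $F_j(P)\lesssim\rho_j(P)\lesssim\varepsilon_j(P)\lesssim1$.

Split the tiles according to the dyadic sizes $\varepsilon_j$ of all the $\varepsilon_j(P)$, the dyadic size $\delta\le1/2$ of $\max_j\rho_j(P)$, and an index $j_0$ attaining this maximum. From now on $\bP$ is one such class and $U=\bigcup R_P$. Fix $\kappa>0$ with $1/p_j+3\kappa\le1/2$ for all $j$, and put
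\[
\Theta_j=\varepsilon_j^\kappa\,(|E_j|/|U|)^{1/p_j}.
\]

\begin{proposition}\label{key}
For every $n\ge2$,
\[
\sum_{P\in\bP}|R_P|\prod_{j=0}^nF_j(P)\lesssim\delta^{(n-3)/2-C}\,|U|\prod_{j=0}^n\Theta_j .
\]
\end{proposition}

The right side equals $\delta^{(n-3)/2-C}\prod\varepsilon_j^\kappa|E_j|^{1/p_j}$. It is summable over the classes once $n>2C+3$, and this gives \eqref{model}. It remains to prove the proposition.

The strong maximal theorem gives $|U|\lesssim\varepsilon_j^{-1-\kappa}|E_j|$, so $\varepsilon_j^{1/2}\lesssim\Theta_j$. Hence
\begin{equation}\label{sup}
\rho_j(P)\lesssim\delta^{1/2}\Theta_j,\qquad\varepsilon_j\lesssim\Theta_j .
\end{equation}
All but at most four factors of each term will be estimated by the first of these bounds.

Write $f=f_{j_0}$. We may assume $\alpha_{j_0}=\beta_{j_0}=1$. Indeed, dividing $\alpha$ by $\alpha_{j_0}$ and multiplying $\xi$ and the $\omega_j'$ by it changes no packet, preserves \eqref{sep}, and only spreads the frequencies further apart. Put $I^*=(\delta^{-1}I)^\sharp$ and $J^*=(\delta^{-1}J)^\sharp$. By Lemma \ref{enlarge}, each $P$ has a \emph{base box} $(I^*\times J^*,\xi^*,\eta^*)$ that is $\delta_1$-large for $f$, where $\delta_1=\delta^C$. Given $P'$ there are at most $\delta^{-C}$ possibilities for $\xi^*$, all within $\delta^{-C}/|I|$ of $\xi$. The same holds for $\eta^*$.

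The tails of the packets will be handled by levels $\ell\ge0$. At level $\ell$ put $K=2^\ell/\delta$, and write $X\lp Y$ for $X\lesssim K^CY$. Fix $D_\ell=(2^\ell/\delta)^{C}\ge 2^\ell$, so large that Corollary \ref{coverA}, with threshold $\delta_1/2$ and $A=2^\ell$, provides a $D_\ell$-cover. Let
\[
\hat I=(D_\ell I^*)^\sharp,\qquad\hat J=(D_\ell J^*)^\sharp,\qquad U_\ell=\bigcup_{P\in\bP}\hat I\times\hat J .
\]
Call $w\ge0$ \emph{moderate} if $\|w\|_q\lp|U|^{1/q}$ for all $1<q<\infty$. Products and maximal functions of moderate functions are moderate.

By Lemma \ref{sol}, the ratio $|E_j\cap U_\ell|/|U|$ is $\lp\varepsilon_j^{1/2}$. It is also at most $|E_j|/|U|$, so its power $1/2-\kappa$ is $\lp\Theta_j$. H\"older's inequality then gives
\begin{equation}\label{holder}
\int w\,\big(M_x1_{E_j\cap U_\ell}\big)^2\lp|U|\Theta_j^2\qquad(w\text{ moderate}).
\end{equation}

We say that $P$ is \emph{coherent in $x$ to order $\ell$} if there is $t$, with $|t-\xi^*||I^*|\le4/\delta_1$, such that all the boxes
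\begin{equation}\label{coherent}
(D_kI^*\times J^*,\,t,\,\eta^*),\qquad0\le k\le\ell,
\end{equation}
are $\delta_1/2$-large. Let $\ell'(P)$ be the least $\ell\ge0$ for which this fails. It is finite because $f\in L^1$. Define $\ell''(P)$ in the same way for the variable $y$. By symmetry we may restrict to tiles with $\ell'(P)\ge\ell''(P)$.

For each such tile fix a number $t$ that works for the order $\ell'(P)-1$; if $\ell'(P)=0$ take $t=\xi$. By \eqref{sep} there are two indices $i,i'$ for which $t$ is at distance at least $2/|I|$ from $\xi+\omega'_i/|I|$ and from $\xi+\omega'_{i'}/|I|$. We may assume that $i,i'$ are the same for all tiles.

Apply Corollary \ref{coverA} with $A=2^\ell$ to the boxes \eqref{coherent} with $k=\ell$, for the tiles with $\ell'(P)>\ell$. We get a forest $\mathcal F_\ell$ with moderate counting function. At each $y\in2^\ell J$ it has a tree with $I_T\supset I$ and $|\xi_T-t|\le1/|I|$.

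For a row $P'$ put $G_j^{P'}(y)=\langle f_j(\cdot,y),\varphi_{P',j}\rangle$. Let $A_\ell=A_\ell(P',j)$ be the set of $y$ that lie in $2^\ell J$ for some tile of the row, and at which one of $\mathcal F_0,\dots,\mathcal F_\ell$ has a tree with
\[
I\subset I_T,\qquad|\xi_T-\xi|\le\delta^{-C}/|I|,\qquad\xi_T\notin\xi+\omega_j'/|I| .
\]
Put $A_{-1}=\emptyset$. These sets increase with $\ell$, and
\begin{equation}\label{contain}
2^\ell J\subset A_\ell(P',j)\qquad\text{for }j\in\{i,i'\}\text{ and }0\le\ell<\ell'(P).
\end{equation}
Below, $d$ is an absolute constant much larger than all the exponents $C$, which do not depend on it.

\begin{lemma}\label{inner}
If $w$ is moderate or $w=1$, then
\[
\sum_{P'}|I|\int_{A_\ell(P',j)}|G_j^{P'}(y)|^2\inf_{x\in I}w(x,y)\,dy\lp|U|\Theta_j^2 .
\]
\end{lemma}

\begin{proof}
Fix $y$ and a tree $T$. For the rows that $T$ puts into $A_\ell$, the functions $e^{-i\alpha_j\xi_Tx}\varphi_{P',j}$ have mean zero, and each $I$ occurs $\lp1$ times. Apply Lemma \ref{tree} to the rows with $\inf_Iw>\mu$, and integrate in $\mu$. This bounds their contribution by $\lp\int_{I_T}b^2w\,dx$, where
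\[
b=\sum_{k\ge0}2^{-(d-1)k}M_x1_{E_j\cap U_{\ell+k}} .
\]
Sum over $T$, integrate in $y$, and use \eqref{holder} at the levels $\ell+k$.
\end{proof}

For $j\in\{i,i'\}$ we have $F_j(P)\le F_j^{\rm in}(P)+F_j^{\rm out}(P)$, where
\[
F_j^{\rm in}(P)=\sum_{0\le\ell<\ell'(P)}\big|\langle G_j^{P'}1_{A_\ell\setminus A_{\ell-1}},\psi_{P'',j}\rangle\big|,\qquad
F_j^{\rm out}(P)=\big|\langle G_j^{P'}1_{\R\setminus A_{\ell'(P)-1}},\psi_{P'',j}\rangle\big| .
\]
We split the sum in Proposition \ref{key} as $\mathrm I+\mathrm{II}$. Term $\mathrm I$ runs over the tiles with $F_j\le2F_j^{\rm in}$ for both $j=i$ and $j=i'$, and term $\mathrm{II}$ over the rest.

\section{Estimates for term I}\label{s:I}

Here the two variables can be treated one after the other, in the spirit of \cite{silva}. Replace $F_i,F_{i'}$ by $F_i^{\rm in},F_{i'}^{\rm in}$, and fix the levels $\ell_1,\ell_2$ in these two sums. Let $\ell=\max(\ell_1,\ell_2)$. Fix a row $P'$, and let $G,G'$ be the two corresponding truncated functions of $y$.

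Consider the tiles of the row for which $\langle G\rangle_{J,2}$ and $\langle G'\rangle_{J,2}$ have given dyadic sizes $a$ and $a'$. By \eqref{contain}, if $\ell_1\ge1$ then $G$ vanishes on $2^{\ell_1-1}J$. Thus
\[
\langle G\rangle_{J,d}\lesssim2^{-(d-2)\ell_1}a,\qquad\langle G'\rangle_{J,d}\lesssim2^{-(d-2)\ell_2}a' .
\]
For the other indices, $\langle G_j^{P'}\rangle_{J,d}\lesssim\varepsilon_j\lesssim\Theta_j$.

Apply Lemma \ref{oned} to the pairs $(J^*,\eta^*)$, for each of the three grids and each of the $\delta^{-C}$ functions $y\mapsto\avg_{I^*}f(x,y)e^{-i\xi^*x}$. This covers our columns by pairs $(J_T,\eta_T)$ with
\[
J\subset J_T,\qquad|\eta-\eta_T|\le\delta^{-C}/|J|,\qquad\sum_T|J_T|\lesssim\delta^{-C}\Big|\bigcup J\Big| .
\]
By \eqref{sep}, for each column covered by $T$ there are two indices $j$ such that $e^{-i\beta_j\eta_Ty}\psi_{P'',j}$ has mean zero. Estimate these two factors by Cauchy--Schwarz and Lemma \ref{tree}. Estimate the others by their suprema, using \eqref{sup} when $j\ne i,i'$. The columns under consideration then contribute
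\[
\lesssim2^{-(d-2)(\ell_1+\ell_2)}\delta^{(n-3)/2-C}\,|I|\,aa'\Big|\bigcup J\Big|\prod_{j\ne i,i'}\Theta_j .
\]
On $\bigcup J$ we have $M_yG\gtrsim a$ and $M_yG'\gtrsim a'$. Hence the sum of $aa'|\bigcup J|$ over $a,a'$ is $\lesssim\int M_yG\,M_yG'\lesssim\|G\|_2\|G'\|_2$. By Lemma \ref{inner},
\[
\sum_{P'}|I|\,\|G\|_2\|G'\|_2\lp|U|\Theta_i\Theta_{i'} .
\]
Summing over $\ell_1,\ell_2$ gives the required bound for term $\mathrm I$.

\section{Estimates for term II}\label{s:II}

Fix a level $\ell$, and let $\bP_\ell=\{P:\ell'(P),\ell''(P)\le\ell\}$. The first lemma attaches to each of these tiles a frequency that depends on $y$ and is far from constant.

\begin{lemma}\label{select}
There are a forest with moderate counting function $N'$ and, for each $P\in\bP_\ell$, a measurable function $\xi_P$ on $\hat J$, with the following properties.
\begin{enumerate}
\item[(a)] For $y\in\hat J$, $\xi_P(y)$ is the frequency of a tree at $y$ with $I_T\supset\hat I$, and $|\xi_P(y)-\xi|\lp1/|I|$.
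\item[(b)] For every $t\in\R$, we have $|\xi_P(y)-t|\gp1/|I|$ on a subset of $\hat J$ of density $\gp1$.
\item[(c)] Fix $(x,y)$, a grid interval $J'\ni y$, and $k\ge0$. Consider the tiles with $x\in\hat I$, with $\hat J\supsetneq J'$ in the grid of $J'$, and with $\osc_{J'}\xi_P\ge2^{-k}/|I|$. They lie in $\lp(1+k)^2N'(x,y)$ rows.
\end{enumerate}
\end{lemma}

\begin{proof}
Corollary \ref{coverA}, applied to the base boxes, gives a \emph{base forest} with moderate counting function. It also gives for each row a grid interval $\omega(P')\ni\xi$, of length $\lp1/|I|$, such that at every $y\in\hat J$ some tree has $I_T\supset\hat I$ and $\xi_T\in\omega(P')$.

Let $J'\subset\hat J$ be in the grid of $\hat J$. Let $\omega$ be a point or an interval of the grid of $\omega(P')$. Call $\omega$ \emph{admissible} on $J'$ if at every $y\in J'$ some base tree has $I_T\supset\hat I$ and $\xi_T\in\omega$. Start with $\omega(P')$ and descend from $\hat J$, choosing for each $J'$ a minimal admissible $\omega_P(J')$ inside the set chosen for its parent. Minimal sets exist because there are only finitely many trees. Let $\xi_P(y)$ be the least frequency of a tree at $y$ with $I_T\supset\hat I$ and $\xi_T\in\bigcap_{J'\ni y}\omega_P(J')$. Then (a) holds, and $\osc_{J'}\xi_P\le|\omega_P(J')|$.

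For (c), fix the grids of $\hat I$ and of $\omega(P')$. Suppose two of the tiles have $\omega_{P_2}(J')\subsetneq\omega_{P_1}(J')$. Minimality forces $\hat I_2\subsetneq\hat I_1$. Therefore
\[
|\omega_{P_2}(J')|\ge2^{-k}/|I_2|\gtrsim2^{-k}/|I_1|\gp2^{-k}|\omega_{P_1}(J')| .
\]
So a nested chain of these intervals has $\lp1+k$ members. Each interval contains the frequency of a tree counted at $(x,y)$, and each belongs to $\lp1+k$ rows. This proves (c).

It remains to arrange (b). Let $\tau$ be a small multiple of $\delta_1$. Let $Y(P')$ be the set of $y$ at which some base tree, with $I_T\supset\hat I$ and $\xi_T\in\omega(P')$, has the following property: two subintervals of $\hat I$, of length at least $\tau\min(|I|,|\omega(P')|^{-1})$, give averages of $f(x,y)e^{-i\xi_Tx}$ that differ by more than $\tau$.

Suppose first that $Y(P')$ has density at most $\tau$ in $J^*$. We claim that for every $t$ we have $|\xi_P(y)-t|>\tau/|\hat I|$ on a subset of $J^*$ of density more than $\tau$. If not, then for all but a proportion $2\tau$ of $y\in J^*$, the averages of $f(x,y)e^{-itx}$ over such subintervals are within $O(\tau)$ of one number $a(y)$. Let $a=\avg_{J^*}a(y)e^{-i\eta^*y}$. We may take $\omega(P')$ to contain $\xi^*$. Then the coefficient of the base box is
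\[
a\avg_{I^*}e^{i(t-\xi^*)x}+O(\tau),
\]
while all the boxes \eqref{coherent} have coefficient $a+O(\tau)$. So $P$ is coherent in $x$ to order $\ell$, a contradiction. Thus (b) holds.

Otherwise $M_y1_{Y(P')}\gp1$ on $\hat J$. At every $y$ where this inequality holds, add the trees $(\hat I,\xi)$ and $(\hat I,\xi+1/|I|)$ to the forest. Redefine $\xi_P$ to equal $\xi$ on the left half of $\hat J$ and $\xi+1/|I|$ on the right half. Then (a) and (b) hold, and the tile is not counted in (c).

We must check that the added trees have a moderate counting function. If $T$ puts $y$ into $Y(P')$, then $f(x,y)e^{-i\xi_Tx}$ has an $L^1$-normalized Haar coefficient $\gp1$ on a grid subinterval of $\hat I$ of length $\gp|I|$. By Bessel's inequality, for fixed $T$ these rows satisfy $\sum_{I\subset I_0}|I|\lp|I_0|$ for every interval $I_0$. Pairing with a test function and using $M_x$, we see that $\sum_{P'}1_{I\times Y(P')}$ is moderate. The added counting function is $\lp\sum_{P'}(M1_{I\times Y(P')})^2$, which is moderate by the Fefferman--Stein inequality \cite{fs}.
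\end{proof}

Exchanging the variables gives a vertical forest, with counting function $N''$, and functions $\eta_P$ on $\hat I$. Put $\N=MN'+MN''$. For $J'\subset\hat J$ in the grid of $\hat J$, let
\[
o_P(J')=|J'|/|\hat J|+|I|\osc_{J'}\xi_P\lp1 .
\]

\begin{lemma}\label{count}
For almost every $(x,y)$, each row and each column contains $\lp\N(x,y)^2$ tiles of $\bP_\ell$ with $(x,y)\in\hat I\times\hat J$. Moreover, for every grid interval $J'\ni y$,
\[
\sum_{P\in\bP_\ell:\ x\in\hat I,\ J'\subset\hat J}o_P(J')^{1/2}\lp\N(x,y)^3,
\]
where $\hat J$ is restricted to the grid of $J'$.
\end{lemma}

\begin{proof}
Fix a row. There are at most $N''(x,y)$ possible values $t$ of $\eta_P(x)$; fix one. By (a) and (b), for a set of $x'\in\hat I$ of density $\gp1$, some tree counted in $N''(x',y)$ has frequency at a distance from $t$ comparable to $1/|J|$, up to factors $K^C$. A given tree has this property for $\lp1$ of the tiles. So there are $\lp\avg_{\hat I}N''(\cdot,y)$ tiles for each $t$. Columns are symmetric.

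The tiles with $|\hat J|\le2^k|J'|$ lie in $\lp(1+k)N''(x,y)$ columns, by (a). Together with (c), this shows that $\lp(1+k)^2\N^3$ tiles have $o_P(J')\ge2^{-k}$. Now sum over $k$.
\end{proof}

The next lemma is the only place where $\Gamma_1\ne\Gamma_2$ is used.

\begin{lemma}\label{bessel}
Each $P\in\bP_\ell$ has two \emph{good} indices with the following property. If $\phi_P$ are bumps for $(P,j)$ supported in $2^\ell R_P$, then
\[
\sum_{P\in\bP_\ell:\ j\text{ good for }P}|R_P|\,|\langle f_j,\phi_P\rangle|^2\lp|U|\Theta_j^2 .
\]
\end{lemma}

\begin{proof}
Fix $P$. After a modulation and a rescaling, $\hat I\times\hat J=[0,1]^2$ and $|\xi_P|,|\eta_P|\lp1$. Let $\Pi_j'$ and $\Pi_j''$ be the orthogonal projections of $L^2([0,1]^2)$ onto the functions of the form
\[
c'(y)e^{i\alpha_j\xi_P(y)x}\qquad\text{and}\qquad c''(x)e^{i\beta_j\eta_P(x)y},
\]
respectively. The norm of $\Pi_j'\Pi_j''$ is that of the integral operator with kernel $e^{i(\beta_j\eta_P(x)y-\alpha_j\xi_P(y)x)}$. Bounding it by the Schatten $4$-norm gives
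\[
\|\Pi_j'\Pi_j''\|^4\le\int_{[0,1]^4}\cos(\alpha_jX-\beta_jY),
\]
where $X=(x-x')(\xi_P(y)-\xi_P(y'))$ and $Y=(y-y')(\eta_P(x)-\eta_P(x'))$.

For a suitable $h\gp1$, all these phases are at most $1$ on the set $\Delta=\{|x-x'|,|y-y'|\le h\}$. If $(\alpha_j,\beta_j)$ and $(\alpha_k,\beta_k)$ are not proportional, it follows that
\[
2-\|\Pi_j'\Pi_j''\|^4-\|\Pi_k'\Pi_k''\|^4\gtrsim\int_\Delta X^2\gtrsim h^C\iint_{[0,1]^2}|\xi_P(y)-\xi_P(y')|^2\gp1 .
\]
Here we chained intervals of length $h/2$ and then used (b). So $1-\|\Pi_j'\Pi_j''\|\gp1$ for all $j$ outside one proportionality class. At least two indices lie outside that class. Otherwise the relations $\sum\alpha_j=\sum\beta_j=0$ would make $\alpha$ and $\beta$ proportional. We call two of them good.

Let $j$ be good, and drop it from the projections. Following von Neumann's method of alternating projections, put
\[
\Psi=\sum_{k\ge0}(\Pi''\Pi')^k\phi_P,\qquad\phi'=(1-\Pi')\Psi,\qquad\phi''=(1-\Pi'')\Pi'\Psi .
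\]
Then $\phi_P=\phi'+\phi''$ and $\|\Psi\|_2\lp1$. Write
\[
\Pi'\Psi=c'(y)e^{i\alpha_j\xi_P(y)x},\qquad\Pi''\Pi'\Psi=c''(x)e^{i\beta_j\eta_P(x)y} .
\]
Each of $c',c''$ is given by an integral in the other variable, and $\Psi=\phi_P+\Pi''\Pi'\Psi$. Hence $c'$ is a bounded Lipschitz function of $(y,\xi_P(y))$, and $c''$ is one of $(x,\eta_P(x))$, with constants $\lp1$.

Return to the original variables and fix $x\in\hat I$. We have shown that
\[
\phi''(x,y)=|\hat I\times\hat J|^{-1}\,b(y)\,e^{i\beta_j\eta_P(x)y},
\]
where $b$ has mean zero on $\hat J$ and $\osc_{J'}b\lp o_P(J')$ for all grid intervals $J'\subset\hat J$. Denote $L^2$-normalized Haar coefficients by subscripts. Since $o_P$ is monotone, the coefficients with $o_P(J')\le2^{-k}$ satisfy $\sum|b_{J'}|^2\lp4^{-k}|\hat J|$. Thus $\sum|b_{J'}|^2o_P(J')^{-1/2}\lp|\hat J|$.

The number $\eta_P(x)$ is the frequency of a vertical tree $T$ at $x$ with $J_T\supset\hat J$. Put $g^T(y)=(f_j1_{U_\ell})(x,y)e^{-i\beta_j\eta_Ty}1_{J_T}(y)$. By Cauchy--Schwarz,
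\[
|\hat J|\,\Big|\avg_{\hat J}g^T\,\overline b\,\Big|^2\lp\sum_{J'\subset\hat J}|g^T_{J'}|^2\,o_P(J')^{1/2}.
\]
Sum over the tiles attached to $T$, one grid at a time. By Lemma \ref{count} the result is
\[
\lp\sum_{J'}|g^T_{J'}|^2\inf_{y\in J'}\N(x,y)^3\le\int|g^T|^2\N^3\,dy .
\]
The last step is Bessel's inequality on each level set of $\N(x,\cdot)$. Summing over $T$ and integrating in $x$, we conclude from \eqref{holder} that
\[
\sum_P|R_P||\langle f_j,\phi''\rangle|^2\lp\int_{E_j\cap U_\ell}\N^4\lp|U|\Theta_j^2 .
\]
The part $\phi'$ is treated in the same way with the variables exchanged.
\end{proof}

We can now estimate term $\mathrm{II}$. By symmetry in $i,i'$ we may assume $F_i\le2F_i^{\rm out}$. Write $\ell'=\ell'(P)$. If $\ell'\ge2$, let $\chi(y)$ be a smooth cutoff supported in $2^{\ell'-1}J$ and equal to $1$ on $2^{\ell'-2}J$. If $\ell'\le1$, let $\chi=0$. By \eqref{contain}, $1_{\R\setminus A_{\ell'-1}}=(1-\chi)-(1-\chi)1_{A_{\ell'-1}}$. Therefore
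\begin{equation}\label{out}
F_i^{\rm out}(P)\lesssim\big|\langle f_i,\varphi_{P',i}\otimes(1-\chi)\psi_{P'',i}\rangle\big|+\sum_{k\ge\ell'}2^{-dk}Z_k(P),
\end{equation}
where $Z_k(P)=\avg_{2^kJ}|G_i^{P'}|1_{A_k(P',i)}$. Lemmas \ref{count} and \ref{inner} at level $k$ give
\begin{equation}\label{Z}
\sum_{P\in\bP_k}|R_P|Z_k(P)^2\lp\sum_{P'}|I|\int_{A_k(P',i)}|G_i^{P'}|^2\inf_I\N^2\,dy\lp|U|\Theta_i^2 .
\end{equation}

Expand each packet, including the one in \eqref{out}, as a constant times $\sum_{k\geq0}2^{-dk}\phi^{(k)}$, where $\phi^{(k)}$ is a bump supported in $2^kR_P$. For the packet in \eqref{out} we may take $\phi^{(k)}=0$ when $k<\ell'-1$. Term $\mathrm{II}$ is then dominated by a sum over $(k_0,\dots,k_n)$ with weights $2^{-d\sum k_j}$.

Fix such a tuple and put $\ell=1+\max k_j$. Only tiles with $\ell''(P)\le\ell'(P)\le\ell$ occur, that is, tiles of $\bP_\ell$. If the $i$th factor comes from a bump, apply Cauchy--Schwarz and Lemma \ref{bessel} to the two good indices. If it is $Z_{k_i}$, pair it with a good index other than $i$ and use \eqref{Z}. Estimate the remaining $n-1$ factors by \eqref{sup}. The tuple contributes
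\[
\lesssim2^{-d\sum k_j}\,2^{C\ell}\,\delta^{(n-1)/2-C}\,|U|\prod_{j=0}^n\Theta_j ,
\]
which is summable. This proves Proposition \ref{key}, and with it the estimate in Theorem \ref{main}.

\section{Counterexamples}\label{s:counter}

The converse is the example of \cite{mptt}, adapted to $n$ functions.

\begin{proposition}
Let $n\ge2$, and let $\Gamma_1=\Gamma_2=\R\alpha$ be non-degenerate. Then no estimate $L^{p_1}\times\dots\times L^{p_n}\to L^r$ with $\sum1/p_j=1/r$ holds uniformly over the symbols \eqref{symbol}.
\end{proposition}

\begin{proof}
Let $V=\alpha^\perp\subset\R^n$. Let $K_1,K_2$ be Schwartz functions on $V$ whose Fourier transforms have compact support away from the origin. Consider
\[
T(f_1,\dots,f_n)(x,y)=\sum_{k=1}^N\iint_{V\times V}K_1(t)K_2(s)\prod_{j=1}^nf_j(x+2^kt_j,y+2^{-k}s_j)\,dt\,ds .
\]
Its symbol satisfies \eqref{symbol} up to a constant independent of $N$. For $t,s\in V$,
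\[
\sum_{j\ge1}\alpha_j(x+2^kt_j)(y+2^{-k}s_j)=-\alpha_0xy+\sum_{j\ge1}\alpha_jt_js_j .
\]
The form $\sum\alpha_jt_js_j$ is non-degenerate on $V$, because $\alpha_0\ne0$. So we can choose $K_1,K_2$ with $c=\iint K_1(t)K_2(s)e^{i\sum\alpha_jt_js_j}\ne0$. Take $f_j=e^{i\alpha_jxy}1_{[-A,A]^2}$. As $A\to\infty$, $|T(f_1,\dots,f_n)|\to N|c|$ uniformly on $[-A/2,A/2]^2$. The norm of $T$ is therefore $\gtrsim N$.
\end{proof}

\section{Further remarks}

The size of $n$ is used only to sum Proposition \ref{key} over $\delta$. That proposition holds for all $n\ge2$, with constants independent of the number of scales. So for $B_{a,b}$ with $a\ne b$, the tiles on which one of the three bounded functions has a coefficient above a fixed threshold always give a bounded sum. When $a=b$, it is exactly such tiles that produce the divergence.

For $n=2$ the gain from small coefficients is too weak to absorb the loss $\delta^{-C}$. We have not tried to optimize $C$, and reaching $n=2$ seems to need an argument with an arbitrarily small power loss.

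\begin{question}
Does Theorem \ref{main} hold with $n_0=2$? In particular, is $B_{a,b}$ bounded for $a\ne b$?
\end{question}

\end{document}
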